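\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\P{\mathbb P}
\def\sB{\mathcal B}
\def\sC{\mathcal C}
\def\sE{\mathcal E}
\def\sI{\mathcal I}
\def\sO{\mathcal O}
\def\sV{\mathcal V}
\def\fp{\mathfrak p}
\def\Kab{K^{\rm ab}}
\def\Gal{{\rm Gal}}
\def\Fr{{\rm Fr}}
\def\ord{{\rm ord}}
\def\length{{\rm length}\,}
\def\ep{\varepsilon}
\def\la{\lambda}

\begin{document}
\title{Abelian points of bounded height on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11G30, 11G50; Secondary 12E25, 37P15}
\keywords{Maximal abelian extension, Northcott property, Frobenius lifts, Hilbert irreducibility, backward orbits.}

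\begin{abstract}
Let $C$ be a curve of genus at least $2$ over a number field $K$. We prove that $C$ has only finitely many points of bounded height over the maximal abelian extension $\Kab$ of $K$. Earlier finiteness theorems for abelian points concern points of sufficiently small height, or cyclotomic integral points of bounded house. The proof adds up the Frobenius and inertia congruences at many primes, using an auxiliary polynomial on a subvariety of a large power of $C$. We deduce a Hilbert irreducibility theorem over $\Kab$ for parameters of bounded height, a finite-level form of the Andrews--Petsche conjecture, and a finiteness theorem for abelian cycles of quadratic polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}
Let $K\subset\overline\Q$ be a number field and $\Kab$ its maximal abelian extension. Write $h$ for the absolute logarithmic Weil height on $\P^N(\overline\Q)$. Since $\Kab$ contains all roots of unity, Northcott's theorem fails for $\P^1(\Kab)$. We show that it holds on every curve of higher genus.

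\begin{Thm}\label{main}
Let $C\subset\P^N$ be a smooth, projective, geometrically irreducible curve of genus $g\geq2$ over a number field $K$. Then for every $c>0$ the set
$$\{x\in C(\Kab):h(x)\leq c\}$$
is finite.
\end{Thm}

The statement does not depend on the embedding, and $h$ may be replaced by $h\circ\pi$ for any non-constant $\pi:C\to\P^1$.

\begin{Rem}
None of the hypotheses can be dropped.
\begin{enumerate}
\item The theorem fails for $\P^1$. It also fails for an elliptic curve with complex multiplication over $K$, whose torsion points are abelian.
\item The whole set $C(\Kab)$ can be infinite. On $y^2=f(x)$, take $x\in K$.
\item On the same curve, taking $x$ to be a root of unity gives infinitely many points of bounded height and of degree at most $2$ over $\Kab$. So ``abelian'' cannot be weakened to ``metabelian''.
\end{enumerate}
\end{Rem}

The theorem constrains sets of bounded height in any dimension.

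\begin{Cor}\label{higher}
Let $X\subseteq\P^N$ be a geometrically irreducible quasi-projective variety over $K$, and let $P\subseteq X(\Kab)$ have bounded height.
\begin{enumerate}
\item An irreducible curve in $X_{\overline\Q}$ of geometric genus at least $2$ contains only finitely many points of $P$.
\item If $P$ is Zariski-dense, then $X_{\overline\Q}$ has no dominant rational map to a curve of genus at least $2$.
\end{enumerate}
\end{Cor}

This applies to the abelian points in each of the following sets: integral points of bounded house as in \cite{JXZ}, preperiodic points and backward orbits of polarized endomorphisms, and periodic points of automorphisms of H\'enon type \cite{Kaw}.

We expect Theorem \ref{main} to hold also for elliptic curves without complex multiplication, and abelian points of bounded height to be non-dense on every variety of general type. We do not prove either statement.

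\subsection{Applications}
The following results are proved in \S\ref{secapp}.

\subsubsection*{Hilbert irreducibility over $\Kab$}
Irreducibility theorems over the cyclotomic closure of $K$ are known for specializations at roots of unity \cite{DZ,Zan}. In higher genus we can allow all abelian parameters of bounded height.

\begin{Thm}\label{HIT}
Let $F\in K[u,z]$ be absolutely irreducible, and assume that the curve $F=0$ has geometric genus at least $2$. Assume also that the Galois group of $F$ over $\overline\Q(u)$ acts doubly transitively on its roots. Then for every $c>0$, the polynomial $F(\alpha,z)$ is irreducible over $\Kab$ for all but finitely many $\alpha\in\Kab$ with $h(\alpha)\leq c$.
\end{Thm}

\subsubsection*{Backward orbits of rational maps}
A rational map of degree $d\geq2$ is \emph{exceptional} if it is a Latt\`es map, or is conjugate over $\overline\Q$ to $z^{\pm d}$ or to a signed Chebyshev polynomial.

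\begin{Thm}\label{back}
Let $f\in K(z)$ be a non-exceptional map of degree at least $2$. There is an integer $n\geq1$, depending only on $f$, with the following property. For every $c>0$, only finitely many $\alpha\in\P^1(\Kab)$ with $h(\alpha)\leq c$ satisfy $(f^{\circ n})^{-1}(\alpha)\subseteq\P^1(\Kab)$.
\end{Thm}

Backward orbits have bounded height, so an infinite backward orbit of $f$ is never contained in $\P^1(\Kab)$. This is the main assertion of the Andrews--Petsche conjecture \cite{AP}, recently proved in \cite{FP} and \cite{JSX}. The results of \cite{FP} imply Theorem \ref{back} with $n$ depending on $c$ and $K$. Here one level serves for all heights and all fields.

\subsubsection*{Cycles of quadratic polynomials}
\begin{Thm}\label{quad}
Let $n\geq4$ and $c>0$. There are only finitely many $\alpha\in\Kab$ with $h(\alpha)\leq c$ such that $z^2+\alpha$ has a point of exact period $n$ in $\Kab$.
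\end{Thm}

\subsection{Motivation and previous results}
Let $K^c\subseteq\Kab$ be the field generated over $K$ by all roots of unity. Loxton's theorem \cite{Lox}, as extended by Dvornicich and Zannier \cite{DZ}, writes an integer of $K^c$ of bounded house as a bounded sum of roots of unity, with coefficients in a finite set. Ji, Xie and Zhang \cite{JXZ} used it to show that an affine dynamical system with a dense, almost invariant set of such points is of monomial type. Their first step does not involve the dynamics: it covers the points by finitely many images of tori. In particular, a curve of positive genus contains only finitely many of them.

That step needs a cyclotomic field, bounded denominators and bounded house. The last two conditions are not preserved by rational changes of coordinates. The intrinsic condition is bounded height, and for it no analogue of Loxton's theorem is known, even over $\Q^c$. Theorem \ref{main} proves what such an analogue over $\Kab$ would predict for curves of higher genus.

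Much is known about abelian points of \emph{small} height. Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ} proved a height gap in $\Kab$, and Baker--Silverman \cite{BS} proved one for abelian varieties. Ferraguti and Pagano \cite{FP} did so for the canonical height of every rational map. Ji, Song and Xie \cite{JSX} classified the polarized endomorphisms with a dense, virtually abelian backward orbit, and Zhang \cite{Zhang} treated the critical height on moduli spaces of polynomials. The last three works rest on equidistribution, and so apply only below some small positive threshold. Theorem \ref{main} has no threshold. We know of no earlier proof of it for any curve, even with $K=\Q$. It also contains the Manin--Mumford theorem for curves whose Jacobian has complex multiplication.

Several ingredients of the proof are borrowed. The local congruences are those of \cite{AD,AZ}. The Zariski closure of the pairs $(x,\sigma x)$ is studied, one prime at a time, in \cite{FP,JSX}. Using many primes in one auxiliary polynomial goes back to Dobrowolski \cite{Dob}. The genus enters through the negativity of the diagonal, as in Mumford \cite{Mum}, and through Raynaud's argument that Frobenius does not lift \cite{Ray}; see also Buium \cite{Bui}. The count of sections by a filtration is in the spirit of Yuan \cite{Yuan}. The new points are the choice of polarization and the estimates in Steps 2--4 of \S\ref{secproof}.

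\subsection{Sketch of the proof}
At a prime $\fp$ of degree one, an abelian point $x$ has a conjugate $\sigma_\fp x$ that is congruent to the Frobenius image of $x$, or is congruent to $x$ without being equal to it. Each such congruence should contribute a constant multiple of $(\log p)/p$ to the height, and the sum of these numbers diverges. The difficulty is to add the contributions, because the conjugates may satisfy unknown algebraic relations.

In Step 1 we fix a finite set $S$ of primes and index conjugates of $x$ by the cube $\{0,1\}^S$. The resulting tuples are dense in a subvariety $V$ of a power of $C$. We have no control over its dimension, degree, singularities or reduction, so all constants must be independent of $V$.

In Step 2 we polarize $V$ by a list of weighted coordinates. The list maximizes the volume, with a penalty for its length.

In Step 3 we show that the components of the reduction of $V$ on which $k$ of the congruences hold identically carry at most a fraction $\rho^k$ of the volume, where $\rho<1$ depends only on $\deg C$. This comes from the maximality in Step 2 and the assumption $g\geq2$.

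In Step 4 we deduce that vanishing to high order at $\fp$ on our points imposes few conditions on a section. In Step 5 we impose these conditions at all $\fp\in S$ at once and apply the product formula.

\section{Preliminaries}
In this section and the next, $C$ is as in Theorem \ref{main}. We write line bundles additively and set
$$L=\sO(1),\qquad \ell=\deg C,\qquad \gamma=\frac1{4\ell}.$$
Let $\fp$ be a prime of $K$ above $p$, with local ring $\sO_\fp$. We call $\fp$ \emph{good} if $p\geq11$, $K_\fp=\Q_p$, and the closure $\sC$ of $C$ in $\P^N_{\sO_\fp}$ is smooth over $\sO_\fp$. All but finitely many primes of degree one are good, so
\begin{equation}\label{diverge}
\sum_{\fp\text{ good}}\frac{\log p}{p}=\infty.
\end{equation}

\subsection{Congruences in abelian extensions}
Let $\fp$ be good, and let $X_i$ and $Y_i$ be the homogeneous coordinates on the two factors of $\sC\times\sC$. We attach an ideal sheaf $\sI$ and an integer $q$ to each of two \emph{types}:
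\begin{align*}
\text{unramified type:}&\quad \sI=\bigl(p,\ X_i^pY_j-X_j^pY_i\bigr)_{i,j},&&q=p;\\
\text{ramified type:}&\quad \sI=\bigl(p,\ (X_iY_j-X_jY_i)^p\bigr)_{i,j},&&q=1.
\end{align*}
The first ideal defines the graph of Frobenius in the special fiber. The second defines a subscheme supported on the diagonal of the special fiber. The next lemma is essentially in \cite{AZ}.

\begin{Lem}\label{cong}
Let $F/K$ be a finite abelian extension, and take the type according to whether $\fp$ is unramified or ramified in $F$. There is $\sigma\in\Gal(F/K)$, non-trivial in the ramified case, with the following property. For every $y\in C(F)$ and every place $v\mid\fp$ of $F$, the ideal $\sI$ pulls back to $(p)$ under the $\sO_{F,v}$-point $(y,\sigma y)$.
\end{Lem}
\begin{proof}
Fix $v$. If $\fp$ is unramified, the Frobenius element satisfies $\sigma a\equiv a^p\pmod p$ on $\sO_{F,v}$.

Suppose that $\fp$ is ramified. By the local Kronecker--Weber theorem, $F_v\subseteq M(\zeta_{p^k})$ for some finite unramified $M/\Q_p$. Take $k$ minimal, so that $k\geq1$. Some $\tau\in\Gal(M(\zeta_{p^k})/M(\zeta_{p^{k-1}}))$ is non-trivial on $F$; let $\sigma$ be its restriction. The automorphism $\tau$ multiplies $\zeta_{p^k}$ by a $p$-th root of unity, and the ring of integers of $M(\zeta_{p^k})$ is $\sO_M[\zeta_{p^k}]$. Hence $\sigma a\equiv a\pmod{1-\zeta_p}$ on $\sO_{F,v}$, and $p$ divides $(1-\zeta_p)^p$.

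In both cases $\sigma$ preserves $v$, and applying the congruence to $v$-primitive coordinates of $y$ proves the assertion at $v$. Since $\sigma$ commutes with $\Gal(F/K)$, the same $\sigma$ works at the other places above $\fp$.
\end{proof}

\subsection{Positivity along the diagonal and the graph of Frobenius}
Let $\sB\to\sC\times\sC$ be the blow-up of $\sI$, and write $\sI\cdot\sO_\sB=\sO(-E)$. Denote by $L_1,L_2$ the two pullbacks of $L$, and by $\Delta$ the pullback of the diagonal of $\sC\times\sC$. Define a line bundle $T$ and a $\Q$-line bundle $\Theta$ on $\sB$ by
\begin{align*}
\text{unramified type:}&\quad T=pL_1+L_2-E,&&\Theta=\tfrac12(pL_1+L_2-E);\\
\text{ramified type:}&\quad T=pL_1+pL_2-E,&&\Theta=\tfrac12(L_1+L_2-\Delta).
\end{align*}
The following lemma is the only place where we use $g\geq2$.

\begin{Lem}\label{pos}
In both types:
\begin{enumerate}
\item $T$, $T+E$ and $2\Theta$ are globally generated;
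\item on $E$ we have $L_2\equiv qL_1$ numerically, and $\Theta-(1+\gamma)qL_1$ is nef.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) follows from the given generators of $\sI$, and from the fact that the forms $X_iY_j-X_jY_i$ generate the ideal of the diagonal.

For (2) we extend the residue field to $k=\overline{\F}_p$. Let $\overline C$ be the special fiber, and $\Omega$ its canonical bundle. In the ramified type, $\Theta$ has degree $\ell+g-1\geq(1+\gamma)\ell$ on the diagonal of $\overline C\times\overline C$, and (2) follows.

In the unramified type, $\sI$ defines the graph of the $k$-linear Frobenius $\Fr:\overline C\to\overline C$. We identify this graph with $\overline C$ by the first projection, so $L_2\equiv pL_1$ on it. The bundle $\sE=\sI/\sI^2$ has rank $2$, and $E=\P(\sE)$ with $-E|_E=\sO_E(1)$. There is an exact sequence
$$0\to\sO\xrightarrow{\ p\ }\sE\to\Fr^*\Omega\to0.$$

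We claim that every line bundle quotient $\varphi:\sE\to M$ has
\begin{equation}\label{quot}
\deg M\geq(p-1)(g-1).
\end{equation}
If $\varphi(p)=0$, then $M=\Fr^*\Omega$ and this is clear. Otherwise let $Z$ be the divisor of the section $\varphi(p)$, so that $\deg M=\deg Z$.

Let $\xi$ be an \'etale coordinate on an open subset of $\sC$, defined over $\sO_\fp$, and let $\xi_1,\xi_2$ be its two pullbacks. Along the graph, $\sI=(p,\xi_2-\xi_1^p)$. On this open set the rational function $u=\varphi(\xi_2-\xi_1^p)/\varphi(p)$ has poles bounded by $Z$. Away from $Z$, the preimage of $\ker\varphi$ in $\sI$ is the ideal $(p^2,\ \xi_2-\xi_1^p-p\tilde u)$, where $\tilde u$ lifts $u$. Thus $\ker\varphi$ defines, independently of $\xi$, the graph of a lift $\widetilde{\Fr}$ of $\Fr$ modulo $p^2$ over $\overline C\setminus Z$. Its differential divided by $p$ is the map
$$\Fr^*\Omega\to\Omega,\qquad \Fr^*d\xi\mapsto\xi^{p-1}d\xi+du.$$
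This map is non-zero because $\xi^{p-1}d\xi$ is not exact, and its poles are bounded by $2Z$. Hence $p(2g-2)\leq2g-2+2\deg Z$, which is \eqref{quot}.

Let $N$ be a line bundle on $\overline C$ of degree $j=(p-1)(g-1)-2g$. For a point $y\in\overline C$, the space $H^1(\sE\otimes N^{-1}(-y))$ is dual to ${\rm Hom}(\sE,N\otimes\Omega(y))$, which vanishes by \eqref{quot}. So $\sE\otimes N^{-1}$ is globally generated, and $\sO_E(1)-N$ is nef. Finally $j\geq p-5\geq p/2$, and on $E$ we have
$$\Theta-(1+\gamma)pL_1\equiv\tfrac12\bigl(\sO_E(1)-2\gamma pL_1\bigr),\qquad\deg(2\gamma pL)=p/2.$$
This proves (2).
\end{proof}

\subsection{Intersection numbers and sections}
Let $Z$ be an integral projective scheme of dimension $t$ over a field. For a power series $Q$ in classes of line bundles, $Q\cdot Z$ denotes the intersection number of its part of degree $t$. Thus $\exp(M)\cdot Z=(M^t\cdot Z)/t!$.

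We use two standard facts \cite[VI.2]{Kol}. First, a product of nef classes is non-negative. Such a product therefore does not decrease if a factor is replaced by a nef class that exceeds it by a nef or an effective class. Second, for line bundles $M$ and $M_0$ with $M$ nef,
\begin{equation}\label{RR}
h^0(Z,nM+M_0)=n^t\exp(M)\cdot Z+O(n^{t-1}).
\end{equation}

\begin{Lem}\label{devissage}
Let $D$ be an effective Cartier divisor supported on the special fiber of an integral, flat, projective $\sO_\fp$-scheme. There is a finite list of integral closed subschemes $Z\subseteq D$, in which each irreducible component $Y$ of $D$ occurs $\ord_Y(D)$ times, such that for every line bundle $M$ on $D$,
$$\length H^0(D,M)\leq\sum_Zh^0(Z,M).$$
\end{Lem}
\begin{proof}
The sheaf $\sO_D$ has a finite filtration whose graded pieces are non-zero ideal sheaves on integral closed subschemes $Z$ \cite[Tag 01YF]{Stacks}. Twist it by $M$. The number of occurrences of $Y$ is the length of $\sO_D$ at the generic point of $Y$.
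\end{proof}

\section{Proof of the main results}\label{secproof}
\begin{proof}[Proof of Theorem \ref{main}]
Put
$$\la=\frac{\gamma}{2+\gamma},\qquad\rho=\frac1{1+\la},\qquad z=\frac{1-\rho}{2}.$$
Since $\rho+z<1$, we can fix a rational number $0<\ep<1$ such that
$$\beta:=(\rho+z)\,z^{-\ep}(1+\ep)^2<1.$$
These constants depend only on $\ell$. Suppose that $P\subseteq C(\Kab)$ is an infinite set of points of height at most $c$. We will prove that every finite set $S$ of good primes satisfies
\begin{equation}\label{goal}
\sum_{\fp\in S}\frac{\log p}{p}\leq\frac{[K:\Q]\,c}{\ep^2(1-\beta)^3}.
\end{equation}
This contradicts \eqref{diverge}.

\medskip
{\bfseries Step 1: A cube of conjugates.}

Fix $S$. After shrinking $P$, we may assume that each $\fp\in S$ is either unramified in $K(x)$ for all $x\in P$, or ramified for all $x\in P$. This gives $\fp$ a type, and hence an ideal $\sI_\fp$ and an integer $q_\fp$. For $x\in P$, let $\sigma_\fp\in\Gal(K(x)/K)$ be given by Lemma \ref{cong}. Set $A=\{0,1\}^S$ and
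$$x_a=\Bigl(\prod_{\fp\in S}\sigma_\fp^{a_\fp}\Bigr)x\quad(a\in A),\qquad\mathbf x=(x_a)_{a\in A}\in C^A(K(x)).$$
Every $x_a$ has height at most $c$.

A \emph{$\fp$-edge} is a pair $(a,a^+)$ of vertices that differ only at $\fp$, with $a_\fp=0$. As the Galois group is abelian, $x_{a^+}=\sigma_\fp x_a$ for every $\fp$-edge. So Lemma \ref{cong} applies to $(x_a,x_{a^+})$. If $\fp$ has ramified type, then $x_a\neq x_{a^+}$, because $x_a$ generates $K(x)$ and $\sigma_\fp\neq1$.

The Zariski closure of the points $\mathbf x$ in the $K$-scheme $C^A$ has an irreducible component $V$ of dimension $t\geq1$. We give $V$ its reduced structure. Shrinking $P$ again, we may assume that the points $\mathbf x$ lie in $V$ and are dense in it.

\medskip
{\bfseries Step 2: Choice of the polarization.}

Let $L_a$ be the pullback of $L$ from the factor $a$, and put
$$w_a=W\prod_{\fp\in S}q_\fp^{-a_\fp},\qquad M_a=w_aL_a.$$
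Here $W$ is a positive integer such that all the numbers $w_a$, $\ep w_a/p$ and $\ep^2w_a/p$ are integers. Since $M_a$ comes from a curve, $M_a^2=0$ and $\exp(M_a)=1+M_a$.

For a finite list $B'$ of vertices, with repetitions allowed, define
$$\Phi(B')=\prod_{b\in B'}(1+M_b)\cdot V.$$
Then $\Phi(B')=O(|B'|^t)$, and $\Phi(A)>0$ because $\sum_aM_a$ is ample. Hence $2^{-|B'|}\Phi(B')$ attains a positive maximum, at some list $B=(b_1,\dots,b_r)$ with $r\geq1$. Write $\Phi=\Phi(B)$, so that
\begin{equation}\label{max}
2^{r-|B'|}\,\Phi(B')\leq\Phi\quad\text{for every list }B'.
\end{equation}
We abbreviate $w_i=w_{b_i}$ and $M_i=M_{b_i}$, and order $B$ so that $w_1\geq\dots\geq w_r$. Our polarization is
$$H=M_1+\dots+M_r,\qquad\text{with}\quad\exp(H)\cdot V=\Phi.$$

Put $r'=r$ if $\sum_iw_i\geq(1-\beta)^{-2}w_1$, and $r'=1$ otherwise. Using $\sum_{s\geq1}s\beta^s=\beta(1-\beta)^{-2}$, we see that in both cases
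\begin{equation}\label{weights}
\sum_{i\leq r'}w_i\geq(1-\beta)^2\sum_{i\leq r}w_i,\qquad
\sum_{s=1}^{r'}\beta^s\sum_{i\leq s}w_i\leq\beta\sum_{i\leq r'}w_i.
\end{equation}

Apply Serre's vanishing theorem on $(\P^N)^A$ to the ideal of $V$. It gives $n_0$ such that, whenever all $n_a\geq n_0$, every section of $\sum_an_aL_a$ on $V$ is the restriction of a multihomogeneous form. For $n\geq1$ we put
$$H_n=nH+n_0\sum_{a\in A}L_a=\sum_{a\in A}n_aL_a.$$
In what follows, implied constants may depend on everything except $n$ and the point $\mathbf x$.

\medskip
{\bfseries Step 3: Few components satisfy many congruences.}

Fix $\fp\in S$ in this step and the next. Let $(a_i,a_i^+)$ be the $\fp$-edge through $b_i$. Let $b_i'$ be its other end, and put $M_i'=M_{b_i'}$.

Take the closure of $V$ in $\sC^A$, and blow up the inverse images of $\sI_\fp$ under the $r$ projections $(a_i,a_i^+)$. Let $\sV$ be the result, or any further blow-up of it with center in the special fiber. It is an integral, flat, projective model of $V$, and each of the $r$ projections lifts to $\sV\to\sB$. Let $E_i$ be the pullback of $E$ under the $i$-th lift. If $\sV_p$ denotes the divisor of $p$, then $0\leq E_i\leq\sV_p$. We write $Y$ for the irreducible components of $\sV_p$, all of dimension $t$, and $\mu_Y$ for their multiplicities.

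Put $k_i=\ep w_i/p$. Let $T_i$ and $\Theta_i$ be the pullbacks of $k_iT$ and $w_{a_i^+}\Theta$ under the $i$-th lift. Since $w_{a_i}=q_\fp w_{a_i^+}$, Lemma \ref{pos} gives the following.
\begin{enumerate}
\item[(a)] $T_i$ and $T_i+k_iE_i$ are globally generated. On $V$ we have $T_i=\ep_i(M_i+M_i')$, where $\ep_i=\ep w_i/w_{a_i}\leq\ep$.
\item[(b)] $\Theta_i$ is nef on both fibers. On $V$ the class $\frac12(M_i+M_i')-\Theta_i$ is zero or effective.
\item[(c)] If $Y\subseteq E_i$, then $\Theta_i-(1+\gamma)M_i$ is nef on $Y$.
\end{enumerate}
For (b) in the ramified type, note that $V$ is not contained in the diagonal of the edge, by Step 1.

\smallskip
{\bfseries Claim.} For $1\leq s\leq r$ and $G\subseteq\{1,\dots,s\}$,
\begin{equation}\label{key}
\sum_{Y\subseteq\bigcap_{i\in G}E_i}\mu_Y\exp(H+T_1+\dots+T_s)\cdot Y\ \leq\ \rho^{|G|}(1+\ep)^{2s}\,\Phi.
\end{equation}

To prove it, set $Q_i=2\la+(1-\la)(1+\Theta_i)$. As $(1-\la)(1+\gamma)=1+\la=1/\rho$, we have
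$$\rho\,Q_i=1+\frac{\Theta_i}{1+\gamma}.$$
On each $Y$ we have $\exp(H)=\prod_{i\leq r}(1+M_i)$. By (c), the left side of \eqref{key} does not decrease if we replace $1+M_i$ by $\rho Q_i$ for all $i\in G$. All classes involved are nef, so we may then extend the sum to all components $Y$. Intersection numbers on the two fibers agree. Hence the left side of \eqref{key} is at most
$$\rho^{|G|}\prod_{i\in G}Q_i\prod_{i\notin G}(1+M_i)\prod_{i\leq s}\exp(T_i)\cdot V.$$
By (a) and (b), this does not decrease if we replace $\exp(T_i)$ by $(1+\ep M_i)(1+\ep M_i')$, and $Q_i$ by
$$\la\cdot2+\frac{1-\la}2(1+M_i)+\frac{1-\la}2(1+M_i').$$
Now write
$$1+\ep M=(1+\ep)\Bigl(\frac{1-\ep}{1+\ep}+\frac{2\ep}{1+\ep}\cdot\frac{1+M}{2}\Bigr)$$
and expand. We obtain $\rho^{|G|}(1+\ep)^{2s}$ times a convex combination of numbers $2^{r-|B'|}\Phi(B')$. Indeed, each list $B'$ arises from $B$ by deleting, moving and adding vertices; a deletion carries the factor $2$, and an addition the factor $1/2$. So \eqref{key} follows from \eqref{max}.

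\medskip
{\bfseries Step 4: Counting the conditions for vanishing.}

Define Cartier divisors
$$D_s=\sum_{i\leq s}k_i\bigl(E_i-(1-\ep)\sV_p\bigr)\qquad(0\leq s\leq r'),$$
with $D_0=0$. After a further blow-up in the special fiber, the fractional ideal $\sum_s\sO(D_s)$ is invertible. Write it as $\sO(D)$. Then $D$ is an effective divisor supported on the special fiber, $D\geq D_s$ for all $s$, and near any point $D$ equals one of the $D_s$. Put
$$m_\fp=\ep\sum_{i\leq r'}k_i=\frac{\ep^2}{p}\sum_{i\leq r'}w_i.$$
We show that
\begin{equation}\label{count}
\length\frac{H^0(\sV,H_n)}{H^0(\sV,H_n-nD)}\leq\beta\,m_\fp\,\Phi\,n^{t+1}+O(n^t).
\end{equation}

Filtering by the multiples of $D$ and using Lemma \ref{devissage}, we bound the left side by
$$\sum_{j=0}^{n-1}\sum_Zh^0(Z,H_n-jD).$$
If $\dim Z<t$, then $h^0(Z,H_n-jD)=O(n^{t-1})$ uniformly in $j$, because $H$ and $-D$ are dominated by a fixed very ample bundle. These terms contribute $O(n^t)$.

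Let $Y$ be a component of $D$. Choose $s=s(Y)$ such that $D=D_s$ near the generic point of $Y$; then $s\geq1$. The divisor $D-D_s$ restricts to an effective Cartier divisor on $Y$, and $\sO(\sV_p)$ is trivial. Together with (a), this shows that $jD+n\sum_{i\leq s}T_i$ has a non-zero section on $Y$ for $0\leq j\leq n$. By \eqref{RR},
\begin{equation}\label{onY}
h^0(Y,H_n-jD)\leq n^t\exp(H+T_1+\dots+T_s)\cdot Y+O(n^{t-1}).
\end{equation}

Put $e_i=\ord_Y(E_i)/\mu_Y\in[0,1]$ and $u_i=k_i(e_i-1+\ep)$. Then
\begin{equation}\label{ordD}
\ord_Y(D)=\mu_Y\sum_{i\leq s}u_i\leq\mu_Y\,\ep\sum_{i\leq s}k_i.
\end{equation}
Near the generic point of $Y$ we have $D_s\geq D_{j-1}$, so $\sum_{i=j}^su_i\geq0$ for $1\leq j\leq s$. The numbers $1/k_i$ are non-decreasing. With the convention $1/k_0=0$, summation by parts gives
$$\sum_{i\leq s}(e_i-1+\ep)=\sum_{j=1}^s\Bigl(\frac1{k_j}-\frac1{k_{j-1}}\Bigr)\sum_{i=j}^su_i\geq0.$$
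Therefore the set $G=\{i\leq s:Y\subseteq E_i\}=\{i\leq s:e_i>0\}$ has at least $(1-\ep)s$ elements. Since $0<z<1$,
$$\sum_{\substack{G\subseteq\{1,\dots,s\}\\|G|\geq(1-\ep)s}}\rho^{|G|}\leq\sum_{G\subseteq\{1,\dots,s\}}\rho^{|G|}z^{s-|G|-\ep s}=\bigl((\rho+z)z^{-\ep}\bigr)^s.$$
Group the components of $D$ according to $(s,G)$. By \eqref{ordD}, \eqref{key} and \eqref{weights},
$$\sum_Y\ord_Y(D)\exp(H+T_1+\dots+T_{s(Y)})\cdot Y\leq\ep\,\Phi\sum_{s=1}^{r'}\beta^s\sum_{i\leq s}k_i\leq\beta\,m_\fp\,\Phi.$$
With \eqref{onY}, this proves \eqref{count}.

We record what the vanishing condition means at our points. Let $v\mid\fp$ be a place of $K(x)$. The point $\mathbf x$ extends to an $\sO_{K(x),v}$-point of $\sV$. By Step 1, every $E_i$ pulls back to the divisor of $p$. So the pullback of $D\geq D_{r'}$ is at least $m_\fp$ times the divisor of $p$. For a form $\Psi$ of multidegree $(n_a)$, put
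$$\|\Psi(\mathbf x)\|_v=|\Psi(\mathbf x)|_v\Big/\prod_{a\in A}|x_a|_v^{n_a},$$
where $|x_a|_v$ is the maximum of the absolute values of the coordinates and $|p|_v=1/p$. Then
\begin{equation}\label{small}
\Psi\in H^0(\sV,H_n-nD)\quad\Longrightarrow\quad\|\Psi(\mathbf x)\|_v\leq p^{-nm_\fp}.
\end{equation}

\medskip
{\bfseries Step 5: The auxiliary polynomial.}

Set
$$\Lambda=\frac1{[K:\Q]}\sum_{\fp\in S}m_\fp\log p.$$
By the choice of $n_0$ and by \eqref{RR}, there are $J=\Phi n^t+O(n^{t-1})$ monomials $\Psi_1,\dots,\Psi_J$ of multidegree $(n_a)$ that are linearly independent on $V$ over $K$. Sending $(c_j)$ to $\sum_jc_j\Psi_j$ defines a homomorphism from $\sO_K^J\cong\Z^{[K:\Q]J}$ to the product, over $\fp\in S$, of the quotients in \eqref{count}. This product has order at most
$$\exp\bigl([K:\Q]\,J\,(\beta\Lambda n+O(1))\bigr).$$
By the box principle, the kernel contains a non-zero vector whose coordinates, in a fixed $\Z$-basis of $\sO_K$, are at most $\exp(\beta\Lambda n+O(1))$ in absolute value. Let $\Psi$ be the corresponding form. It does not vanish identically on $V$, so $\Psi(\mathbf x)\neq0$ for some $x\in P$.

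Let $F=K(x)$. The product formula gives
$$\sum_v\frac{[F_v:\Q_v]}{[F:\Q]}\log\|\Psi(\mathbf x)\|_v=-\sum_{a\in A}n_ah(x_a)\geq-cn\sum_{i\leq r}w_i-O(1).$$
On the left, the archimedean places contribute at most $\beta\Lambda n+O(\log n)$. The places above a prime $\fp\in S$ have total weight $1/[K:\Q]$, so by \eqref{small} the places above $S$ contribute at most $-\Lambda n$. The other places contribute at most $0$. Dividing by $n$ and letting $n\to\infty$, we get
$$(1-\beta)\Lambda\leq c\sum_{i\leq r}w_i.$$
By \eqref{weights}, $m_\fp\geq\ep^2(1-\beta)^2p^{-1}\sum_{i\leq r}w_i$. Substituting this proves \eqref{goal}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{higher}]
We may replace $K$ by a finite extension $K'$, since $\Kab\subseteq(K')^{\rm ab}$. So we may assume that the curve, or the rational map, is defined over $K$. On a dense open subset of its domain, a rational map over $K$ sends abelian points of bounded height to abelian points of bounded height. For (1), apply this to the birational map from the curve to its smooth projective model. For (2), apply it to the given map: the image of $P$ is dense in the target curve, and hence infinite. Both parts now follow from Theorem \ref{main}.
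\end{proof}

\section{Proofs of the applications}\label{secapp}
Let $\pi:Y\to\P^1$ be a Galois cover with group $G$, where $Y$ is a smooth, projective, geometrically irreducible curve, and $Y$, $\pi$ and the action of $G$ are defined over $K$. Let $\alpha\in\P^1(\Kab)$ be outside the branch locus, and choose $y\in\pi^{-1}(\alpha)$. The orbit of $y$ under $\Gal(\overline\Q/\Kab)$ is its orbit under a subgroup $G_\alpha\subseteq G$. This is the decomposition group of $\alpha$ over $\Kab$, and is well defined up to conjugacy.

\begin{Lem}\label{decomp}
For every $c>0$, the curve $Y/G_\alpha$ has genus at most $1$ for all but finitely many $\alpha\in\P^1(\Kab)$ with $h(\alpha)\leq c$.
\end{Lem}
\begin{proof}
The image of $y$ in $Y/G_\alpha$ is a $\Kab$-point above $\alpha$, so it has bounded height. Apply Theorem \ref{main} to the finitely many quotients of $Y$ of genus at least $2$.
\end{proof}

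\begin{proof}[Proof of Theorem \ref{HIT}]
Let $Y\to\P^1$ be the geometric Galois closure of the cover defined by $F$. Enlarging $K$ only strengthens the conclusion, so we may assume that Lemma \ref{decomp} applies. For all but finitely many $\alpha$, if $F(\alpha,z)$ is reducible over $\Kab$, then $G_\alpha$ is intransitive on the roots of $F$.

By double transitivity, the permutation representation on the roots is $\mathbf 1\oplus U$ with $U$ irreducible. The representation $H^0(Y,\Omega_Y)$ has no $G$-invariants. By Frobenius reciprocity, the multiplicity of $U$ in it is therefore the genus of $F=0$, which is at least $2$. An intransitive subgroup fixes a non-zero vector of $U$. So if $G_\alpha$ is intransitive, then $Y/G_\alpha$ has genus $\dim H^0(Y,\Omega_Y)^{G_\alpha}\geq2$. Lemma \ref{decomp} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{back}]
Let $Y_n\to\P^1$ be the geometric Galois closure of $f^{\circ n}$. We recall the well-known reason why some $Y_n$ has genus at least $2$. The ramification index $\nu_n(y)$ of $Y_n$ above $y$ is the least common multiple of the local degrees of $f^{\circ n}$ at the preimages of $y$. It divides $\nu_{n+1}(y)$. The limit $\nu(y)\in\Z_{>0}\cup\{\infty\}$ exceeds $1$ exactly on the postcritical set.

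If every $Y_n$ has genus at most $1$, the Riemann--Hurwitz formula gives $\sum_y(1-1/\nu(y))\leq2$. Then $f$ is postcritically finite, and its orbifold has non-negative Euler characteristic. Such a map is exceptional; see \cite[\S9]{DH} and \cite{Mil}.

Fix $n$ such that $Y_n$ has genus at least $2$, and enlarge $K$ so that Lemma \ref{decomp} applies to $Y_n$. If $\alpha$ is not a branch point and $(f^{\circ n})^{-1}(\alpha)\subseteq\P^1(\Kab)$, then $G_\alpha$ is trivial. The lemma allows only finitely many such $\alpha$ of height at most $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
The pairs $(\alpha,z)$ in which $z$ has exact period $n$ for $z^2+\alpha$ lie on the $n$-th dynatomic curve. This curve is defined over $\Q$ and is geometrically irreducible, and its genus is at least $2$ for $n\geq4$ \cite{Bou,Mor}. The function $\alpha$ is non-constant on it. Apply Theorem \ref{main} to its smooth projective model.
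\end{proof}

\end{document}
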